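\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Kadison--Singer for Cuts:\\ Halving Every Cut of a Highly Connected Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a $k$-edge-connected multigraph. We prove that its edges can be
colored red and blue so that each color receives a $\frac12\pm O(k^{-1/8})$
fraction of every cut. The bound does not depend on the size of $G$, and
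nothing is assumed about effective resistances.

The proof first works in one metric on the vertices. Edges that are dense
at their own length scale acquire small resistance from cheap shortcuts.
The other edges, apart from a set of small total length, can be matched
with almost geodesic routes of shorter edges. A fixed point makes one
mixture of these decompositions serve all cuts. Greedy cancellation along
the routes and rank-one Kadison--Singer rounding then give the signs.

As applications, every weighted graph of large connectivity has an integer
rounding that nearly preserves all cuts, and $G$ can be partitioned into
$\Omega(k)$ spanning subgraphs that each approximate all its cuts after
scaling. The last statement contains the strong thin tree theorem, of which
we obtain a proof that does not rely on the earlier one.
\end{abstract}

\section{Introduction}

The solution of the Kadison--Singer problem splits a graph into two
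spectrally similar halves when all its edges have small effective
resistance \cite{mss,ho}. Large edge connectivity is a weaker hypothesis,
and it does not suffice for a spectral conclusion \cite{ao,kathuria}. For
cuts, a random splitting works once the connectivity is large compared with
the logarithm of the number of vertices \cite{karger}. We show that large
connectivity alone is enough.

\begin{theorem}[Cut signing]\label{thm:main}
Let $G=(V,E)$ be a $k$-edge-connected multigraph. There are signs
$\chi_e\in\{-1,1\}$ such that
\[
 \Bigl|\sum_{e\in\delta(S)}\chi_e\Bigr|\le Ck^{-1/8}\,|\delta(S)|
 \qquad\text{for every }S\subseteq V .
\]
\end{theorem}

Graphs are finite and loopless, and $\delta(S)$ is the set of edges with
exactly one end in $S$. The letters $C,c$ denote positive absolute
constants that may change between occurrences. We prove a local version, in
which a second graph supplies the connectivity.
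Theorem~\ref{thm:main} is the case $F=H=G$.

\begin{theorem}[Local form]\label{thm:local}
Let $F$ be a multigraph and $H$ a nonnegatively weighted graph on $V$, and
let $k>0$. Suppose that $H(\delta(S))\ge k$ whenever $S$ separates the ends
of an edge of $F$. Then there are signs $\chi\in\{-1,1\}^F$ with
\[
 \Bigl|\sum_{e\in\delta_F(S)}\chi_e\Bigr|
 \le Ck^{-1/8}\bigl(|\delta_F(S)|+H(\delta(S))\bigr)
 \qquad\text{for every }S\subseteq V .
\]
\end{theorem}

The exponent $1/8$ cannot be replaced by any number larger than $1/2$
(Proposition~\ref{prop:lower}). We do not determine the best exponent. The
proof uses a fixed point theorem and does not give an efficient algorithm.

\subsection{The shortcuts and the routes}

Two different mechanisms can balance a cut. The first is spectral. Suppose
that we can add an auxiliary graph $D$, with cuts comparable to those of
$G$, in which certain edges of $G$ have small resistance. Kadison--Singer
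rounding then signs those edges with small error in every cut.

The second mechanism is visible in an example. Take a path with $2^L$
steps, each made of $k$ parallel edges, and add a chord over every dyadic
interval. When $L\gg k$, the cut defined by an initial segment consists
mostly of chords, and the long chords have resistance of order one. These
chords can nevertheless be balanced by alternating the sign from one dyadic
level to the next. In any metric, a chord is no longer than the two chords
beneath it together, and the differences telescope to the length of the
path. Each chord cancels against a \emph{route} of shorter edges.

We show that these two mechanisms suffice for every graph. Fix a metric $d$
on $V$. Connectivity provides a spanning tree whose length is $O(1/k)$
times the total length of the edges. At each length scale, cluster the
vertices. The edges in the dense part of the cluster graph are handled by
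shortcuts to the cluster centers. The remaining edges at that scale have
total length at most a bounded multiple of the tree length. There may be
arbitrarily many scales, however, and we cannot pay this amount at each.

For these sparse edges we follow a tour of the tree and straighten it scale
by scale. Near a given edge there are three possibilities. If the tour
bends, straightening shortens it. If it is straight but misses the other
end of the edge, the Hausdorff content of the tree drops at this scale.
Otherwise the tour runs along the edge and gives a route for it. Tour
length and content are both monotone, so the first two cases cost a bounded
multiple of the tree length over all scales together.

It remains to remove the dependence on $d$. The minimax theorem would give
a mixture of decompositions that is cheap in every cut. Routes coming from
different metrics could then depend on one another cyclically, and greedy
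cancellation would have no order in which to proceed. A fixed point
supplies a mixture in which all decompositions are adapted to a single
metric. Length in that metric gives the order.

\subsection{Spectral motivation and related bounds}

A spanning tree is $\alpha$-thin if it contains at most an $\alpha$
fraction of every cut. Goddyn conjectured that large connectivity forces a
tree of small thinness \cite{goddyn}. The strong form of the conjecture
asks for thinness $O(1/k)$. For $n$ vertices, Asadpour, Goemans, M\k{a}dry,
Oveis Gharan and Saberi obtained $O(\log n/(k\log\log n))$ \cite{agm}, and
Anari and Oveis Gharan obtained $\mathrm{poly}(\log\log n)/k$ \cite{ao}.
The strong form was proved in a September 2026 preprint of OpenAI
\cite{openai}. We do not use that theorem, and we have not compared its
proof with ours.

Thinness is an upper bound for one tree, which is free to avoid most edges.
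Theorem~\ref{thm:main} colors all edges and bounds each color from both
sides in every cut. Klein, Olver and Yeoh recently found a spanning tree
whose removal leaves connectivity $k-o(k)$. They also split a
$k$-edge-connected graph into parts of connectivity $(1-\theta)k$ and
$\theta'k$, where $\theta'>0$ depends on $\theta$ \cite{koy}. Those results
concern minimum cuts. For all cuts, Karger's sampling theorem gives
relative error $O(\sqrt{(\log n)/k})$ \cite{karger}. To our knowledge, no
bound tending to zero with $k$, uniformly in $n$, was known. Linear-size
sparsifiers \cite{bss,rr} preserve all cuts, but they reweight the edges.

Our starting point was Kathuria's higher-rank signing theorem, with its
application to spectrally thin trees and its discussion of the gap between
resistance and connectivity \cite{kathuria}. The idea of reducing
resistances by a cut-dominated auxiliary matrix, chosen by duality against
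metrics, is due to Anari and Oveis Gharan \cite{ao}. They also showed that
it cannot make all resistances small. Charging non-flat scales to the
length of a connecting curve is the principle of Jones's traveling salesman
theorem \cite{jones}. Related potentials remove the sum over scales in the
analysis of light spanners \cite{cw}. The form needed here is proved
directly.

\paragraph{Organization.}
Section~\ref{sec:plans} defines the decompositions and states the outside
results that we use. Sections~\ref{sec:tour} and~\ref{sec:one} construct a
cheap decomposition for one metric. Section~\ref{sec:fixed} passes to all
cuts, and Section~\ref{sec:signs} chooses the signs. The applications and
two obstructions are in Section~\ref{sec:apps}.

\section{Plans and their cost}\label{sec:plans}

Fix $F,H,k$ as in Theorem~\ref{thm:local}, with $F$ nonempty. Also fix
\[
 0<\eps\le\frac1{100},\qquad \eta=\eps^2,\qquad
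 \omega=\lceil\eps^{-2}\rceil .
\]
For a pseudometric $d$ on $V$ and an edge $e=uv$, write $d(e)=d(u,v)$. For
a multigraph or weighted graph $D$, let $d(D)$ be the sum of its edge
lengths, counted with weights. The cut pseudometric of $S$ is
$d_S(u,v)=|\mathbf1_S(u)-\mathbf1_S(v)|$. Thus $d_S(F)=|\delta_F(S)|$ and
$d_S(H)=H(\delta(S))$.

Let $b_e$ be a signed incidence vector of $e$, and let $L_D$ be the
Laplacian of $D$. The resistance of $e$ in $D$ is the least $\lambda$ with
$b_eb_e^\top\preceq\lambda L_D$. Resistance obeys the triangle inequality
and does not increase when edges are added. In an unweighted multigraph,
the resistances of the edges sum to at most the number of nonisolated
vertices.

\subsection{Routes and plans}

A \emph{route} for an edge $e=uv$ of $F$ is a list of distinct oriented
edges $(u_1,v_1),\ldots,(u_m,v_m)$ of $F$, where $m\ge0$. These edges are
its \emph{links}, and their set is $P_e$. Put $v_0=u$ and $u_{m+1}=v$. The
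pairs $v_iu_{i+1}$, for $0\le i\le m$, are its \emph{jumps}, and their
multiset is $J_e$. The \emph{defect} of the route is the linear functional
\[
 Y_e(d)=d(P_e)+2d(J_e)-d(e).
\]
Every pseudometric satisfies $d(e)\le d(P_e)+d(J_e)$. Hence
$d(e)-d(P_e)\le d(J_e)\le Y_e(d)$. Also $d(P_e)-d(e)\le Y_e(d)$, so
\begin{equation}\label{eq:defect}
 |d(e)-d(P_e)|\le Y_e(d)\qquad\text{for every pseudometric }d .
\end{equation}

A \emph{plan} is a partition $F=F_0\cup F_1\cup F_2$ into
\emph{discarded}, \emph{spectral} and \emph{routed} edges, together with
the following data.
\begin{enumerate}
\item[(P1)] A graph $D$ on $V$ with integer weights in $[0,3\omega|F|]$,
 in which every edge of $F_1$ has resistance at most $3\eps^2$.
\item[(P2)] A route for each $e\in F_2$. The sets $P_e$ are pairwise
 disjoint subsets of $F_2$.
\end{enumerate}
There are finitely many plans. The cost of a plan is
\begin{equation}\label{eq:cost}
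 \cost(d)=d(F_0)+\sum_{e\in F_2}Y_e(d)+\eps\,d(D).
\end{equation}
It is linear in $d$ and nonnegative on pseudometrics. A route is
\emph{adapted} to $d$ if $d(f)\le d(e)/2$ for all $f\in P_e$. A plan is
adapted to $d$ if all its routes are.

\begin{proposition}[One metric]\label{prop:one}
There is an absolute constant $C_0$ such that every metric $d$ on $V$ has
an adapted plan with
\[
 \cost(d)\le \mathcal B(d):=C_0\bigl(\eps\,d(F)+\eps^{-7}d(H)/k\bigr).
\]
\end{proposition}

This is proved in Section~\ref{sec:one}.

\subsection{Outside results}

Besides Kakutani's fixed point theorem, we use two published results. The
first is a refinement of the theorem of Marcus, Spielman and Srivastava.

\begin{theorem}[Kyng, Luh and Song \cite{kls}]\label{thm:kls}
Let $\xi_i$ be finitely many independent real random variables with finite
supports, and let $z_i$ be vectors in $\R^n$. There are values $\chi_i$ in
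the support of $\xi_i$ such that, in operator norm,
\[
 \Bigl\|\sum_i(\chi_i-\E\xi_i)z_iz_i^\top\Bigr\|
 \le4\Bigl\|\sum_i\Var(\xi_i)\,(z_iz_i^\top)^2\Bigr\|^{1/2}.
\]
\end{theorem}

The second is the integrality gap of the Steiner forest relaxation.

\begin{theorem}[Agrawal, Klein and Ravi \cite{akr}; Goemans and Williamson
\cite{gw}]\label{thm:forest}
Let $d$ be a metric on $V$, and let some pairs of vertices be prescribed.
Suppose that a nonnegatively weighted graph $X$ has $X(\delta(S))\ge1$ for
every $S$ separating a prescribed pair. Then some forest on $V$ connects
every prescribed pair and has length at most $2d(X)$.
\end{theorem}

\section{How a short tour pays for sparse edges}\label{sec:tour}

Throughout this section, $d$ is a metric on $V$, and $T$ is a tree on a
subset of $V$ with length $w=d(T)>0$. Let $g$ be the least integer for
which $\Gamma=2^g\ge400/\eta$. Then $g=O(\log(1/\eps))$.

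A set $A\subseteq F$ of edges with both ends in $T$ is \emph{scattered} if
it has a finite partition $A=A_0\cup A_1\cup\cdots$ with the following
properties, for scales of the form $\rho_j=\Gamma^j\rho_0$.
\begin{enumerate}
\item[(S1)] Every $e\in A_j$ satisfies $\rho_j\le d(e)<2\rho_j$.
\item[(S2)] Every $e=u_ev_e\in A_j$ has an \emph{anchor} $a_e\in V(T)$
 with $d(a_e,u_e)\le\eta\rho_j$. The anchors of distinct edges of $A_j$
 are more than $\eta\rho_j$ apart.
\end{enumerate}
A subset of a scattered set is scattered. If $A_j$ is nonempty, then
$\rho_j\le w$. Put $\sigma_j=100\rho_j/\Gamma$, so that
\begin{equation}\label{eq:scales}
 \sigma_{j+1}=100\rho_j,\qquad
 \sigma_j\le\frac{\eta\rho_j}4\le\frac{\eps\rho_j}{400}.
\end{equation}

\subsection{The content of the tree}

Embed $V$ isometrically in $\ell_\infty^V$ by $v\mapsto d(v,\cdot)$, and
write $|p-q|$ for distance in that space. Draw each edge of $T$ as a
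segment, and attach one more segment of length $10w$ at a vertex of $T$.
Let $K$ be the union of these segments. Then $\diam K\ge10w$. Traversing
every segment twice gives a closed polygon $\gamma_0$ with image $K$ and
length $W=22w$.

For $t>0$, define the Hausdorff content
\[
 h(t)=\inf\Bigl\{\sum_{U\in\mathcal U}\diam U:\
 \mathcal U\text{ is a finite cover of }K
 \text{ by sets of diameter at most }t\Bigr\}.
\]
The function $h$ is nonincreasing. Cutting $\gamma_0$ into short pieces
shows that $h\le W$. The drops $\Delta_j=h(\sigma_j)-h(\sigma_{j+1})$
therefore satisfy
\begin{equation}\label{eq:drops}
 \Delta_j\ge0,\qquad\sum_j\Delta_j\le W .
\end{equation}
We use three elementary facts.
\begin{enumerate}
\item[(C1)] If $Z\subseteq K$ is connected, the members of a finite cover
 that meet $Z$ have total diameter at least $\diam Z$. Indeed, for
 $p,q\in Z$, the image of $Z$ under $z\mapsto|z-p|$ contains $[0,|p-q|]$.
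 The image of a member $U$ lies in an interval of length $\diam U$.
\item[(C2)] For $p\in K$ and $0<t\le w$, there is a connected set
 $Z(p,t)\subseteq K$ of diameter at least $t$ that lies within distance
 $t$ of $p$. Follow $\gamma_0$ from $p$ until the distance first equals
 $t$.
\item[(C3)] Suppose that every cover admissible for $h(\sigma_j)$ has
 disjoint subfamilies whose unions have diameter at most $\sigma_{j+1}$,
 and that replacing each subfamily by its union lowers the total diameter
 by at least $x$ in all. Then $\Delta_j\ge x$.
\end{enumerate}

Choose a maximal set $N_j\subseteq A_j$ whose anchors are pairwise more
than $20\rho_j$ apart.

\begin{lemma}[Crowded anchors]\label{lem:crowded}
For every $j$,
\[
 \tfrac13\eta\rho_j|A_j|\le\Delta_j+42\rho_j|N_j| .
\]
\end{lemma}
\begin{proof}
Write $\rho=\rho_j$, and take a cover admissible for $h(\sigma_j)$. The
sets $Z(a_e,\eta\rho/3)$, for $e\in A_j$, are pairwise more than
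$\eta\rho/3>\sigma_j$ apart. No member of the cover meets two of them. By
(C1), the members meeting any one of them have total diameter at least
$\eta\rho/3$.

Assign each $e\in A_j$ to an edge of $N_j$ whose anchor is within $20\rho$
of $a_e$. For each edge of $N_j$, merge all members associated with the
edges assigned to it. The resulting set lies within $21\rho$ of its anchor,
so it has diameter at most $42\rho\le\sigma_{j+1}$. Now apply (C3).
\end{proof}

\subsection{One pass through the scales}

\begin{lemma}[Routing a fixed fraction]\label{lem:pass}
Every scattered set $A$ has a subset $B$ whose edges have adapted routes,
with pairwise disjoint link sets contained in $B$, such that
\begin{equation}\label{eq:pass}
 d(B)\ge\frac{\eta}{252}\,d(A)-\frac{15W}{\eps},\qquad
 \sum_{e\in B}Y_e(d)\le13\eps\,d(B)+\frac{162W}{\eps}.
\end{equation}
\end{lemma}
\begin{proof}
Subdivide $\gamma_0$ so that every side has length at most $\sigma_0$. We
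process $j=0,1,\ldots$ in order and maintain a closed polygon $\gamma$,
initially $\gamma_0$. The only operation on $\gamma$ replaces a run of
consecutive sides by the single side joining its ends. The length of
$\gamma$ therefore never increases.

Each side of $\gamma$ stands for an arc of $\gamma_0$ with the same ends.
We call the image of this arc the \emph{shadow} of the side. Shadows are
connected, and together they cover $K$. A side may also carry a label,
which is an edge of $B$. Initially no side is labeled. We maintain two
invariants at the start of scale $j$.
\begin{enumerate}
\item[(I1)] Every shadow has diameter at most $\sigma_j$.
\item[(I2)] If a side has label $f$, then $f$ comes from an earlier scale.
 The two ends of the side are within $\eps d(f)$ of $u_f$ and $v_f$,
 respectively.
\end{enumerate}

\emph{The three cases.}
Suppose that $A_j$ is nonempty, and write $\rho=\rho_j$ and
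$\sigma=\sigma_j$. By (I1), every side has length at most $\sigma$, and
every point of $K$ is within $\sigma$ of a vertex of $\gamma$. In
particular, $\gamma$ has length at least $2(10w-2\sigma)>8\rho$.

For $e\in N_j$, choose a vertex $p$ of $\gamma$ within $\sigma$ of $a_e$.
Then
\begin{equation}\label{eq:nearu}
 |p-u_e|\le\sigma+\eta\rho\le\eps\rho .
\end{equation}
Follow $\gamma$ from $p$ in each direction, stopping at the last vertex
reached within length $4\rho$. This gives an arc $I_e$ with ends $p^-,p^+$
and
\[
 8\rho-2\sigma<\len(I_e)\le8\rho .
\]
The arc lies within $4\rho+\sigma$ of $a_e$. The arcs of different edges of
$N_j$ are thus disjoint, and we may treat them simultaneously.
\begin{itemize}
\item Call $e$ \emph{bent} if $\len(I_e)-|p^--p^+|\ge\eps\rho/10$. Replace
 $I_e$ by one unlabeled side.
\item Call $e$ \emph{forked} if it is not bent and every vertex of $I_e$ is
 more than $\eps\rho$ from $v_e$. Make no change.
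\item Otherwise call $e$ \emph{aligned}. Choose a vertex $q$ of $I_e$ with
 $|q-v_e|\le\eps\rho$. It differs from $p$, since $d(e)\ge\rho$. Let
 $I'_e$ be the part of $I_e$ from $p$ to $q$. The route of $e$ is the list
 of labels on $I'_e$, ordered and oriented as they are traversed. Put $e$
 in $B$, and replace $I'_e$ by one side with label $e$.
\end{itemize}
A new shadow has diameter at most $8\rho+2\sigma\le\sigma_{j+1}$, so (I1)
persists. Invariant (I2) follows from \eqref{eq:nearu} and the choice of
$q$. A label is placed only once and disappears when it is used, so the
link sets are disjoint. Links come from earlier scales, so the routes are
adapted.

\emph{Bent edges.}
Write $\rho(e)=\rho_j$ for $e\in A_j$. A bent edge shortens $\gamma$ by at
least $\eps\rho(e)/10$. Hence
\begin{equation}\label{eq:bent}
 \sum_{e\text{ bent}}\rho(e)\le\frac{10W}{\eps}.
\end{equation}

\emph{Forked edges.}
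Let $e\in N_j$ be forked. Let $Z$ be the union of the shadows of the sides
of $I_e$. This set is connected and contains $p^-$ and $p^+$, so
\[
 \diam Z\ge8\rho-2\sigma-\eps\rho/10 .
\]
Every point of $Z$ is within $\sigma$ of a vertex of $I_e$. Thus
$Z'=Z(v_e,\eps\rho/2)$ is at distance more than $\eps\rho/2-\sigma>\sigma$
from $Z$.

In a cover admissible for $h(\sigma)$, no member meets both $Z$ and $Z'$.
By (C1), the members meeting $Z\cup Z'$ have total diameter at least
$8\rho-2\sigma+2\eps\rho/5$. Since $|p-v_e|\le(2+\eps)\rho$, all these
members lie within $4\rho+2\sigma$ of $p$. Their union has diameter at most
$8\rho+4\sigma$. Merging them therefore saves at least
\[
 2\eps\rho/5-6\sigma\ge\eps\rho/4 .
\]
The subfamilies belonging to different forked edges of $N_j$ are disjoint,
because their anchors are more than $20\rho$ apart. Fact (C3) and
\eqref{eq:drops} give
\begin{equation}\label{eq:forked}
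 \sum_{e\text{ forked}}\rho(e)\le\frac4\eps\sum_j\Delta_j\le\frac{4W}\eps .
\end{equation}

\emph{The length of $B$.}
By \eqref{eq:bent} and \eqref{eq:forked}, we have
$\sum_j\rho_j|N_j|\le d(B)+14W/\eps$. Lemma~\ref{lem:crowded} and
\eqref{eq:drops} now give
\[
 d(A)\le2\sum_j\rho_j|A_j|
 \le\frac6\eta\Bigl(W+42\,d(B)+\frac{42\cdot14\,W}\eps\Bigr)
 \le\frac{252}\eta\Bigl(d(B)+\frac{15W}\eps\Bigr).
\]
This is the first inequality in \eqref{eq:pass}.

\emph{The defects.}
Let $e$ be aligned. The triangle inequality gives
$|p^--p^+|\le\len(I_e)-\len(I'_e)+|p-q|$. Since $e$ is not bent,
\[
 \len(I'_e)\le|p-q|+\eps\rho(e)/10\le(1+3\eps)d(e).
\]
By (I2), a side with label $f$ has length at least $(1-2\eps)d(f)$. It
follows that
\[
 d(P_e)-d(e)\le3\eps\,d(e)+2\eps\,d(P_e).
\]
Let $\Lambda_e$ be the total length of the unlabeled sides of $I'_e$. Each
jump can be compared with a path that moves to $I'_e$, follows unlabeled
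sides, and leaves $I'_e$ again. By (I2), \eqref{eq:nearu} and the choice of
$q$,
\[
 d(J_e)\le2\eps\,d(e)+2\eps\,d(P_e)+\Lambda_e .
\]
Consequently $Y_e(d)\le7\eps\,d(e)+6\eps\,d(P_e)+2\Lambda_e$.

Disjointness gives $\sum_{e\in B}d(P_e)\le d(B)$. An unlabeled side is
either an initial side or a side of length at most $8\rho(e)$ created by a
bent edge $e$. Each side is removed at most once. By \eqref{eq:bent},
\[
 \sum_{e\in B}\Lambda_e\le W+80W/\eps\le81W/\eps .
\]
Summing the bound on $Y_e(d)$ proves the second inequality in
\eqref{eq:pass}.
\end{proof}

\begin{corollary}[Routing almost everything]\label{cor:route}
Every scattered set $A$ has a partition $A=A'\cup B$ and adapted routes for
the edges of $B$, with pairwise disjoint link sets contained in $B$, such
that
\[
 d(A')+\sum_{e\in B}Y_e(d)\le14\eps\,d(A)+C\eps^{-3}\log(1/\eps)\,w .
\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:pass} to the edges not yet routed, starting each pass
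from a fresh copy of $\gamma_0$. Continue while those edges have total
length greater than $\eps\,d(A)+8000W/(\eps\eta)$. By \eqref{eq:pass}, each
pass routes at least an $\eta/504$ fraction of their length. There are
therefore $O(\eta^{-1}\log(1/\eps))$ passes. Let $A'$ be the final
remainder, and add the defect bounds in \eqref{eq:pass}.
\end{proof}

\section{A plan for one metric}\label{sec:one}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Apply Theorem~\ref{thm:forest} with $X=H/k$, prescribing the ends of each
edge of $F$. We obtain a forest of length at most $2d(H)/k$ in which every
edge of $F$ has both ends in one component. Fix a component $T$ of length
$w>0$, and let $F_T$ be the edges of $F$ with ends in it.

\emph{Clusters.}
For each scale $\rho=2^i$, with $i\in\mathbb Z$, consider the edges of
$F_T$ satisfying $\rho\le d(e)<2\rho$. Choose a maximal set of
\emph{centers} in $V(T)$ that are pairwise more than $\eta\rho$ apart.
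Assign to each vertex $v$ of $T$ a center $\bar v$ within distance
$\eta\rho$. Replacing each edge $uv$ by $\bar u\bar v$ gives a multigraph
on the centers. It is loopless because $\rho>2\eta\rho$.

Put $M=\lceil\eps^{-3}\rceil$. Repeatedly delete a center whose current
degree is less than $M$. Make it the anchor of the edges deleted with it,
and give these edges distinct numbers in $\{1,\ldots,M\}$. The multigraph
that remains is the \emph{core} at scale $\rho$.

\emph{The core.}
If the core has $m$ edges, it has at most $2m/M$ vertices. The resistances
of its edges sum to at most $2m/M$. Hence at most $2\eps m$ of them have
resistance greater than $\eps^2$ in the core. Discard the corresponding
edges of $F_T$. They account for at most a $4\eps$ fraction of the total
length of the edges represented in this core. Declare the other edges
represented in the core spectral.

For each edge $e=uv$ represented in the core, add to $D$ the edge
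$\bar u\bar v$ with weight one and the edges $u\bar u$ and $v\bar v$ with
weight $\omega$. Omit loops. Then $D$ contains the core, so a spectral edge
has resistance at most $\omega^{-1}+\eps^2+\omega^{-1}\le3\eps^2$ in $D$.
The length added to $D$ on account of $e$ is at most
\[
 d(e)+2\eta\rho+2\omega\eta\rho\le4d(e).
\]
Over all scales and components, the weights of $D$ are at most
$3\omega|F|$. Thus (P1) holds. The cores contribute at most $8\eps\,d(F)$
to \eqref{eq:cost}.

\emph{The deleted edges.}
Group the deleted edges of $F_T$ by their number and by the residue of $i$
modulo $g$. Each group is scattered: its scales differ by powers of
$\Gamma$, and at one scale its anchors are distinct centers. There are
$Mg=O(\eps^{-3}\log(1/\eps))$ groups. Apply Corollary~\ref{cor:route} to
each group, discarding $A'$ and routing $B$. The groups are disjoint, so
(P2) holds and the plan is adapted. Their total contribution to the cost is
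at most
\[
 14\eps\,d(F_T)+C\eps^{-6}\log^2(1/\eps)\,w
 \le14\eps\,d(F_T)+C\eps^{-7}w .
\]
Sum over the components of the forest.
\end{proof}

\section{A common plan from a fixed point}\label{sec:fixed}

For a probability distribution $\pi$ on plans, let $\cost_\pi$ be the
expected cost. The next statement gives both a cost bound for all cuts and
a common order for all routes.

\begin{proposition}[An ordered mixture]\label{prop:fixed}
There are a metric $d^*$ and a distribution $\pi$ on plans adapted to $d^*$
such that
\[
 \cost_\pi(d_S)\le\mathcal B(d_S)+\eps\qquad\text{for every }S\subseteq V .
\]
\end{proposition}
\begin{proof}
Let $\iota$ be the metric in which distinct vertices are at distance one.
Choose $\zeta>0$ with $\zeta\mathcal B(\iota)\le\eps$. Let $\mathcal M$ be
the set of all $\zeta\iota+d$, where $d$ is a pseudometric with distances
at most one. This is a compact convex set of metrics. Let $\Pi$ be the
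simplex of distributions on the finite set of plans.

For $d\in\mathcal M$, let $\Pi(d)$ consist of the distributions supported
on plans that are adapted to $d$ and satisfy $\cost(d)\le\mathcal B(d)$. It
is a face of $\Pi$, and it is nonempty by Proposition~\ref{prop:one}. For
each plan, these requirements are closed conditions on $d$. Hence
$d\mapsto\Pi(d)$ has closed graph.

For $\pi\in\Pi$, let $\mathcal M(\pi)$ be the set of maximizers of
$\cost_\pi-\mathcal B$ on $\mathcal M$. The objective is linear in the
metric and jointly continuous. Thus $\mathcal M(\pi)$ is nonempty and
convex, and $\pi\mapsto\mathcal M(\pi)$ has closed graph.

Kakutani's theorem \cite{kakutani} says that a correspondence from a
nonempty compact convex subset of Euclidean space to itself, with closed
graph and nonempty convex values, has a fixed point. Apply it to
$(d,\pi)\mapsto\mathcal M(\pi)\times\Pi(d)$. We obtain
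$d^*\in\mathcal M(\pi)$ and $\pi\in\Pi(d^*)$. Every plan in the support of
$\pi$ is adapted to $d^*$, and for every $S$,
\[
 (\cost_\pi-\mathcal B)(\zeta\iota+d_S)
 \le(\cost_\pi-\mathcal B)(d^*)\le0 .
\]
Linearity and $\cost_\pi(\iota)\ge0$ give
$\cost_\pi(d_S)\le\mathcal B(d_S)+\zeta\mathcal B(\iota)$.
\end{proof}

\section{Existence by cancellation and rounding}\label{sec:signs}

Fix $d^*$ and $\pi$ from Proposition~\ref{prop:fixed}. Probabilities and
expectations over plans refer to $\pi$. Let $r_f$ and $q_f$ be the
probabilities that $f$ is routed and spectral, respectively. Put
\[
 P(e,f)=\Pr(e\text{ is routed and }f\in P_e),\qquad \overline D=\E D .
\]
Condition (P2) and adaptedness give
\begin{equation}\label{eq:congestion}
 \sum_eP(e,f)\le r_f,\qquad
 P(e,f)>0\ \Longrightarrow\ d^*(e)>d^*(f).
\end{equation}

The routes first give a fractional coloring. It falls short of a signing
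only to the extent that an edge is spectral.

\begin{lemma}[Cancellation along routes]\label{lem:cancel}
There are signs $\tau_f\in\{-1,1\}$ such that $y_f=(1-q_f)\tau_f$
satisfies, for every pseudometric $d$,
\[
 \Bigl|\sum_{f\in F}y_fd(f)\Bigr|
 \le\E\Bigl[d(F_0)+\sum_{e\in F_2}Y_e(d)\Bigr].
\]
\end{lemma}
\begin{proof}
We define $\tau_f$ and an auxiliary number $c_f\in[-1,1]$ in order of
decreasing $d^*(f)$. When $f$ is reached, \eqref{eq:congestion} shows that
its load
\[
 \ell_f=\sum_ec_eP(e,f)
\]
is already determined and satisfies $|\ell_f|\le r_f$. Choose $\tau_f$ with
$\tau_f\ell_f\le0$. Then $|r_f\tau_f+\ell_f|=r_f-|\ell_f|\le r_f$. We can
therefore choose $c_f\in[-1,1]$ with
\[
 r_fc_f=r_f\tau_f+\ell_f .
\]
Multiplying by $d(f)$ and summing gives
\[
 \sum_fr_f\tau_fd(f)
 =\sum_ec_e\Bigl(r_ed(e)-\sum_fP(e,f)d(f)\Bigr)
 =\E\sum_{e\in F_2}c_e\bigl(d(e)-d(P_e)\bigr).
\]
By \eqref{eq:defect}, the absolute value is at most
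$\E\sum_{e\in F_2}Y_e(d)$. Finally, $|y_f-r_f\tau_f|=1-q_f-r_f$ is the
probability that $f$ is discarded. This difference contributes at most
$\E\,d(F_0)$.
\end{proof}

\begin{lemma}[Spectral rounding]\label{lem:round}
There are signs $\chi_f\in\{-1,1\}$ such that, for every $S\subseteq V$,
\[
 \Bigl|\sum_{f\in F}(\chi_f-y_f)d_S(f)\Bigr|
 \le10\eps\bigl(d_S(F)+d_S(\overline D)\bigr).
\]
\end{lemma}
\begin{proof}
Put $L=L_F+L_{\overline D}$. On the range of $L$, define
$z_f=L^{-1/2}b_f$. Then $\sum_fz_fz_f^\top\preceq I$. Averaging (P1) over
the plans in which $f$ is spectral gives
\[
 q_f\,b_fb_f^\top\preceq3\eps^2L_{\overline D}\preceq3\eps^2L,
 \qquad\text{so}\qquad q_f\|z_f\|^2\le3\eps^2 .
\]
Let $\xi_f$ be independent random signs with means $y_f$. Their variances
are $1-(1-q_f)^2\le2q_f$. Hence
\[
 \sum_f\Var(\xi_f)(z_fz_f^\top)^2
 =\sum_f\Var(\xi_f)\|z_f\|^2z_fz_f^\top\preceq6\eps^2I .
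\]
Since $4\sqrt6<10$, Theorem~\ref{thm:kls} gives signs with
\[
 -10\eps L\preceq\sum_f(\chi_f-y_f)b_fb_f^\top\preceq10\eps L .
\]
Evaluate these quadratic forms at $\mathbf1_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $k<100^8$, any signing works with $C=100$. Otherwise take
$\eps=k^{-1/8}$. Lemmas~\ref{lem:cancel} and~\ref{lem:round}, followed by
Proposition~\ref{prop:fixed}, give
\[
 \Bigl|\sum_{f\in\delta_F(S)}\chi_f\Bigr|
 \le10\cost_\pi(d_S)+10\eps\,d_S(F)
 \le10\mathcal B(d_S)+10\eps+10\eps\,d_S(F).
\]
If $d_S(F)=0$, the left side vanishes. Otherwise $\eps\le\eps\,d_S(F)$.
Since $\eps^{-7}/k=\eps$, we have
$\mathcal B(d_S)=C_0\eps\,(d_S(F)+d_S(H))$, and the theorem follows.
\end{proof}

\section{Integer rounding and thin spanning trees}\label{sec:apps}

The error in Theorem~\ref{thm:local} is summable over dyadic values of $k$.
We can therefore apply the theorem repeatedly without a loss that depends
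on the size of the graph.

\begin{corollary}[Rounding all cuts]\label{cor:round}
Let $x_e\ge0$ be weights on the edges of a multigraph, with
$x(\delta(S))\ge k>0$ for all $\emptyset\ne S\subsetneq V$. There are
integers $n_e\in\{\lfloor x_e\rfloor,\lceil x_e\rceil\}$ such that
\[
 |n(\delta(S))-x(\delta(S))|\le Ck^{-1/8}x(\delta(S))
 \qquad\text{for every }S\subseteq V .
\]
\end{corollary}
\begin{proof}
If $k$ is below an absolute constant, round every weight down. Otherwise,
round the weights down to multiples of $2^{-J}$, with $J$ so large that the
total change is at most $k^{7/8}$. Call the result $x^J$. The relative
change in every cut is at most $k^{-1/8}$.

For $j=J,\ldots,1$, let $F^j$ consist of the edges on which $x^j$ is an odd
multiple of $2^{-j}$. Sign $F^j$ by Theorem~\ref{thm:local}, using
$H=2^jx$ and connectivity $2^jk$. Obtain $x^{j-1}$ by adding $2^{-j}\chi_e$
on these edges. Its entries are multiples of $2^{-(j-1)}$ and remain
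between $\lfloor x_e\rfloor$ and $\lceil x_e\rceil$.

We have $2^{-j}|\delta_{F^j}(S)|\le x^j(\delta(S))$. If
$x^j(\delta(S))\le2x(\delta(S))$, this step therefore changes the cut by at
most $3C(2^jk)^{-1/8}x(\delta(S))$. The sum of these bounds over $j$ is
$O(k^{-1/8})x(\delta(S))$. For large $k$, this also maintains the assumed
factor of two by induction. Take $n=x^0$.
\end{proof}

In particular, give every edge of a $k$-edge-connected graph the same
weight $p<1$. If $p\ge C\theta^{-8}/k$, we obtain a subgraph containing a
$(1\pm\theta)p$ fraction of every cut. Independent sampling gives this
conclusion for $p\ge C\theta^{-2}(\log|V|)/k$ \cite{karger}.

\begin{corollary}[Equal parts]\label{cor:parts}
Let $G=(V,E)$ be $k$-edge-connected, and let $t$ be an integer with
$1\le t\le ck$. There is a partition $E=E_1\cup\cdots\cup E_t$ such that,
for every $i$ and every $S\subseteq V$,
\[
 \Bigl||E_i\cap\delta(S)|-\frac{|\delta(S)|}t\Bigr|
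 \le C\Bigl(\frac tk\Bigr)^{1/8}\frac{|\delta(S)|}t .
\]
\end{corollary}
\begin{proof}
We split recursively. Suppose that a subgraph $G'$ is to be divided into
$t'\ge2$ parts, and that each of its cuts is within a factor two of $t'/t$
times the corresponding cut of $G$. Give its edges weight
$p=\lfloor t'/2\rfloor/t'\in[1/3,1/2]$. This weighted graph has
connectivity at least $kt'/(6t)$.

Corollary~\ref{cor:round} splits $G'$ into two subgraphs with shares $p$
and $1-p$ of every cut, up to relative error $C(t/(kt'))^{1/8}$. Divide
them into $\lfloor t'/2\rfloor$ and $\lceil t'/2\rceil$ parts,
respectively. Along each branch of the recursion, the next value of $t'$ is
at most two thirds of the previous one. The relative errors therefore sum
to $O((t/k)^{1/8})$. For small $c$ this sum is at most $1/4$, which
maintains the factor of two and proves the claim.
\end{proof}

\begin{corollary}[A partition into thin subgraphs]\label{cor:thin}
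The edges of a $k$-edge-connected multigraph can be partitioned into
$\max\{1,\lfloor ck\rfloor\}$ connected spanning subgraphs, each containing
at most a $C/k$ fraction of every cut.
\end{corollary}
\begin{proof}
If $ck<1$, take the whole graph. Otherwise use $t=\lfloor ck\rfloor$ in
Corollary~\ref{cor:parts}, with $c$ so small that the relative error is at
most $1/2$. Each part then meets every nontrivial cut and contains at most
a $3/(2t)$ fraction of it.
\end{proof}

Any spanning tree of any of these parts is $O(1/k)$-thin. The existence of
one such tree is the theorem of \cite{openai}.

\subsection{Two limits of the theorem}

The complete graph bounds the possible exponent. The argument is the
classical one of Erd\H{o}s and Spencer \cite{es}.

\begin{proposition}\label{prop:lower}
Every signing of the $k$-edge-connected graph $K_{k+1}$ has a nontrivial
cut with imbalance at least $ck^{-1/2}$ times its size.
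\end{proposition}
\begin{proof}
Divide the vertices into sets $X,Y$ of nearly equal size. Choose random
signs $\alpha_u$ on $X$, and then the best signs $\beta_v$ on $Y$.
Khintchine's inequality gives a choice with
$\sum_{u\in X,v\in Y}\alpha_u\beta_v\chi_{uv}\ge ck^{3/2}$. Hence the
signed sum over the edges between some $X'\subseteq X$ and
$Y'\subseteq Y$ has absolute value at least $ck^{3/2}/4$. Twice this sum
equals
\[
 \chi(\delta(X'))+\chi(\delta(Y'))-\chi(\delta(X'\cup Y')).
\]
One of these three cuts has imbalance $\Omega(k^{3/2})$, and every cut has
size $O(k^2)$.
\end{proof}

Under resistance hypotheses, the direct-sum method of \cite{kathuria}
balances several Laplacians with one signing. Under connectivity alone,
this already fails for two graphs with common edge labels. The example uses
Hoffman's set system of large discrepancy \cite{matousek}.

\begin{proposition}\label{prop:two}
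For every $k\ge1$ and $\theta>0$, there are two $k$-edge-connected
multigraphs with the same edge labels such that every signing has, in one
of them, a nontrivial cut with imbalance at least $1-\theta$ times its
size.
\end{proposition}
\begin{proof}
Let $q\ge k$. Take the complete $q$-ary rooted tree of depth $q$, with
leaves $1,\ldots,n$ from left to right. The first graph has vertices
$0,\ldots,n$, with $k$ parallel path edges between consecutive vertices.
For each nonroot node whose descendant leaves are $i,\ldots,j$, add a chord
between $i-1$ and $j$. The second graph is a path whose steps are classes
of parallel edges. Each set of $q$ sibling chords forms one class, and all
the path edges of the first graph form one more.

If some sibling set is entirely negative, it is a monochromatic cut of the
second graph. Otherwise, descend from the root through positive children to
a leaf $i$. In the first graph, the cut of $\{0,\ldots,i-1\}$ consists of
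$q$ positive chords and $k$ path edges. Its relative imbalance is at least
$(q-k)/(q+k)$. Take $q$ large.
\end{proof}

\section{AI Usage}
The proofs and the text of this paper were produced by an AI model. They
have not been formally verified.

\begin{thebibliography}{99}
\bibitem{akr} A.~Agrawal, P.~Klein and R.~Ravi. When trees collide: an
approximation algorithm for the generalized Steiner problem on networks.
\emph{SIAM J. Comput.} 24 (1995).
\bibitem{ao} N.~Anari and S.~Oveis Gharan. Effective-resistance-reducing
flows, spectrally thin trees, and asymmetric TSP. \emph{FOCS}, 2015.
\bibitem{agm} A.~Asadpour, M.~Goemans, A.~M\k{a}dry, S.~Oveis Gharan and
A.~Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the
asymmetric traveling salesman problem. \emph{Oper. Res.} 65 (2017).
\bibitem{bss} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan
sparsifiers. \emph{SIAM J. Comput.} 41 (2012).
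\bibitem{cw} S.~Chechik and C.~Wulff-Nilsen. Near-optimal light spanners.
\emph{ACM Trans. Algorithms} 14 (2018).
\bibitem{es} P.~Erd\H{o}s and J.~Spencer. Imbalances in $k$-colorations.
\emph{Networks} 1 (1972).
\bibitem{goddyn} L.~Goddyn. Some open problems I like. Problem list, 2004.
\bibitem{gw} M.~Goemans and D.~Williamson. A general approximation
technique for constrained forest problems. \emph{SIAM J. Comput.} 24
(1995).
\bibitem{ho} N.~Harvey and N.~Olver. Pipage rounding, pessimistic
estimators and matrix concentration. \emph{SODA}, 2014.
\bibitem{jones} P.~Jones. Rectifiable sets and the traveling salesman
problem. \emph{Invent. Math.} 102 (1990).
\bibitem{kakutani} S.~Kakutani. A generalization of Brouwer's fixed point
theorem. \emph{Duke Math. J.} 8 (1941).
\bibitem{karger} D.~Karger. Random sampling in cut, flow, and network
design problems. \emph{Math. Oper. Res.} 24 (1999).
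\bibitem{kathuria} T.~Kathuria. A walk from free probability to matrix
discrepancy III: higher rank Kadison--Singer and spectrally thin trees.
arXiv:2609.21279, 2026.
\bibitem{koy} N.~Klein, N.~Olver and Z.~S.~Yeoh. Removing spanning trees
better than Nash-Williams. arXiv:2612.02321, 2026.
\bibitem{kls} R.~Kyng, K.~Luh and Z.~Song. Four deviations suffice for rank
1 matrices. \emph{Adv. Math.} 375 (2020).
\bibitem{mss} A.~Marcus, D.~Spielman and N.~Srivastava. Interlacing
families II: mixed characteristic polynomials and the Kadison--Singer
problem. \emph{Ann. of Math.} 182 (2015).
\bibitem{matousek} J.~Matou\v{s}ek. \emph{Geometric Discrepancy}. Springer,
1999.
\bibitem{openai} OpenAI. The strong thin tree conjecture. Preprint,
\texttt{github.com/openai/math}, September 2026.
\bibitem{rr} V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers.
arXiv:2606.28147, 2026.
\end{thebibliography}

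\end{document}
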